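# Polynomial-Time Methods for Min-Max Optimization on CAT(0) Cube Complexes Without Geometric Penalties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study geodesically convex (g-convex) minimization and min-max problems on CAT(0) cube complexes, a family of Hadamard spaces that includes the space of phylogenetic trees. Their curvature is in general unbounded below, so the geometric penalties in Riemannian rates are infinite. We give a deterministic algorithm whose running time is polynomial in the description of the complex and in $\log(1/\varepsilon)$, although the complex may have exponentially many cubes. It applies to objectives supported from below by sums of distance functions, which covers Karcher means, medians, circumcenters and their distributionally robust versions. In particular, the mean of a set of phylogenetic trees can be computed in polynomial time, by rounding the solution of one second-order cone program. Some restriction on the objective is necessary: general g-convex functions require exponentially many queries, and so do $k$-submodular functions for $k\ge3$.

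## 1 Introduction

Averaging data in a curved space, protecting the average against a change of weights, and imposing distance constraints all lead to min-max problems that are g-convex in one variable and concave in the other. Martínez-Rubio, Roux, Criscitiello and Pokutta [MRCP23] gave accelerated algorithms for such problems on Hadamard manifolds. Their rates contain a power of the geometric penalty $\zeta=\Theta(1+D\sqrt{|\kappa_{\min}|})$, where $D$ is the diameter of the domain and $\kappa_{\min}$ is a lower bound on the curvature. They asked how far penalties can be reduced, and what hardness the geometry really causes.

For general objectives, a dependence on $\zeta$ is unavoidable [HM21, CB23, Cri26, WZZ+26]. Accordingly, Criscitiello, Martínez-Rubio and Boumal [CMB23] asked for an analogue of the ellipsoid method with cost polynomial in $\zeta$ and the dimension, and logarithmic in $1/\varepsilon$. One of their motivating applications is computing medians in phylogenetics. The space used there, the tree space of Billera, Holmes and Vogtmann [BHV01], is a CAT(0) cube complex with $\zeta=\infty$. To our knowledge, no algorithm polynomial in the input size and $\log(1/\varepsilon)$ was known in that space, even for the mean.

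**Table 1.** Our results and earlier work. Here $n$ is the number of coordinates describing the complex.

| Method | Space | Problem | Complexity |
|---|---|---|---|
| [MRCP23] | Hadamard manifolds | smooth min-max | accelerated, penalty $\operatorname{poly}(\zeta)$ |
| [CMB23] | constant curvature | g-convex | $O(\zeta\dim^2\log^2(1/\varepsilon))$ queries |
| [Stu03, Bač14] | Hadamard spaces | means, medians | sublinear convergence |
| [OP11], [Hay21] | tree space, cube complexes | distance between two points | polynomial time |
| **Theorems 5, 6** | cube complexes | min and min-max with distance subgradients | $\operatorname{poly}(n,\log(1/\varepsilon))$ time |
| **Corollary 8** | tree space | mean | one cone program, then rounding |
| **Theorem 9** | cube complexes | general g-convex | $2^{\Omega(n)}$ queries |

**Main results.** Existing methods face two limitations in these spaces.

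- (a) Methods that only move along geodesics have sublinear guarantees. The known linear rates need a finite $\zeta$.
- (b) Methods that optimize one cube at a time must choose among exponentially many cubes, even to find a descent direction at a single vertex.

We remove both. Our main tool is an exact convex relaxation. On the union of all cubes containing a vertex, the distance to any point $p$ of the complex extends to an explicit convex function on a box (Proposition 3). Most points of the box lie outside the complex. Each of them can nevertheless be rounded to a point of the complex that is at least as close to *every* $p$ simultaneously (Theorem 4).

This lets the Euclidean ellipsoid method search all cubes at a vertex at once. We obtain polynomial-time minimization (Theorem 5) and min-max optimization (Theorem 6). In contrast, arbitrary g-convex objectives are exponentially hard, even if a query reveals the objective on a whole cube (Theorem 9).

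### 1.1 Related Work

**Min-max optimization in curved spaces.** Extragradient methods on manifolds were analyzed in [ZZS23, JLV22], and accelerated methods in [MRCP23]. All of these rates depend on a curvature bound.

**Tree space and cube complexes.** Owen and Provan [OP11] compute geodesics in tree space in polynomial time, using vertex covers of a bipartite incompatibility graph. Ardila, Owen and Sullivant [AOS12] introduced the encoding of complexes that we use, and found shortest paths through a prescribed sequence of cubes by cone programming. Hayashi [Hay21] computes approximate geodesics in all CAT(0) cube complexes in polynomial time.

For means, the standard algorithms are Sturm's inductive scheme [Stu03, MOP15] and Bačák's proximal splitting [Bač14]. Optimization within orthants and partial criteria for locating the optimal orthant appear in [MOP15, SPM18, AAA+20]. Lewis, López-Acedo and Nicolae [LLN24] run cutting-plane methods cube by cube. Our rounding is a nonlinear relative of the persistence theorem for vertex packing [NT75].

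**Restricted notions of subgradient.** Supporting an objective by Busemann functions gives curvature-free sublinear rates [GLLN24, CK25]. Our oracle is the counterpart of that idea with anchors at finite distance, and it allows sums.

### 1.2 Preliminaries: Definitions and Notations

We write $|\cdot|$ for the Euclidean norm. Given two relations $\prec$ and $\sim$ between distinct indices in $\{1,\dots,n\}$, with $\sim$ symmetric, define

$$
\mathcal X=\left\{x\in[0,1]^n:\ \begin{array}{l}x_i=1\text{ or }x_j=0\quad\text{whenever }i\prec j,\\ x_i=0\text{ or }x_j=0\quad\text{whenever }i\sim j\end{array}\right\}.\tag{1}
$$

Let $d(x,p)$ be the Euclidean length of a shortest path from $x$ to $p$ inside $\mathcal X$. If $(\prec,\sim)$ is a *poset with inconsistent pairs*, then $\mathcal X$ is a CAT(0) cube complex, and every finite CAT(0) cube complex arises in this way [AOS12]. Such a poset is our input.

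We use three properties of CAT(0) spaces [Stu03]. Geodesics exist and are unique. The distance is jointly convex along pairs of geodesics. A weighted average $F$ of squared distances, with minimizer $x^*$, satisfies $F(x)-F(x^*)\ge d^2(x,x^*)$. A function is *g-convex* if it is convex along every geodesic.

A *vertex* is a point $v\in\mathcal X\cap\{0,1\}^n$. To *root* the complex at $v$, replace $x_i$ by $1-x_i$ whenever $v_i=1$. Every clause then holds at $0$, so it again has one of the two forms in (1). We keep the names $\prec,\sim$ for the new relations; our proofs do not need them to be transitive. For a rooted complex, put

$$
Q=\{u\in[0,1]^n:\ u_j=0\text{ whenever }i\prec j\text{ for some }i\},\qquad S=Q\cap\mathcal X.
$$

The set $Q$ is a box, and $S$ is the *star* of the root. A point $u\in Q$ lies in $S$ exactly when $u_iu_j=0$ for all $i\sim j$. Every point of $\mathcal X$ whose coordinates are all below $1$ lies in $S$.

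*Polynomial time* means oracle-polynomial time in the bit model [GLS88]. Accuracies and Lipschitz constants are written in binary. We use these standard facts.

**Fact 1** ([GLS88, Sections 3.2, 4.3, 4.4]). The following take polynomial time.

1. Given a Lipschitz convex function on a nonempty rational polytope that can be evaluated to any accuracy, find a rational feasible $\delta$-minimizer.
2. Given a norm with $|\xi|\le\|\xi\|\le\sqrt n|\xi|$ that can be evaluated to any accuracy, and a rational $\xi_0$, find a rational $g$ such that $\langle g,\xi\rangle\le\|\xi\|$ for all $\xi$ and $\langle g,\xi_0\rangle\ge\|\xi_0\|-\delta$.
3. Given a routine that returns a nonzero rational $g$ at each rational $u\in[0,1]^k$, make $O(k^2\log(2k/\eta))$ queries such that no cube of side $\eta$ in $[0,1]^k$ lies in all the resulting halfspaces $\{u':\langle g,u'-u\rangle\le0\}$. This is the ellipsoid method.

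### 1.3 Problem Setting

We consider

$$
\min_{x\in\mathcal X}\max_{y\in\mathcal Y}f(x,y),
$$

where $\mathcal Y$ is a nonempty rational polytope. The function $f$ is g-convex in $x$, concave in $y$, and $L$-Lipschitz in each variable. A pair $(\hat x,\hat y)$ is an *$\varepsilon$-saddle point* if $\max_yf(\hat x,y)-\min_xf(x,\hat y)\le\varepsilon$. We assume $\varepsilon\le L$, and access each $f(\cdot,y)$ through the following oracle.

**Definition 2.** A *distance subgradient oracle* for $F:\mathcal X\to\mathbb R$ takes a rational $x\in\mathcal X$ and an accuracy $\delta>0$. It returns a function with rational data

$$
m=a+\sum_l b_l\,d(\cdot,p_l),\qquad p_l\in\mathcal X,\quad b_l\ge0,\quad\sum_lb_l\le L,
$$

such that $m\le F$ on $\mathcal X$ and $m(x)\ge F(x)-\delta$.

The anchors $p_l$ may lie anywhere in the complex and may change between queries.

## 2 An Exact Convex Relaxation

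We view a path from $x\in S$ to $p\in\mathcal X$ as a schedule: coordinate $i$ moves from $x_i$ to $p_i$ during a time interval $[\sigma_i,\tau_i]$. The order constraints between these intervals can be chosen independently of $x$.

Let $J=\{j:p_j>0\}$. A *schedule for $p$* is a pair $\sigma,\tau\in[0,1]^n$ such that

$$
\sigma\le\tau,\qquad \sigma_i=0\ \text{ for }i\notin J,\qquad \tau_i\le\sigma_j\ \text{ if }j\in J\text{ and }(i\prec j\text{ or }i\sim j).\tag{2}
$$

Define

$$
\|\xi\|_p^2=\min_{\text{schedules for }p}\ \sum_{i=1}^n\frac{\xi_i^2}{\tau_i-\sigma_i},\tag{3}
$$

with $0/0=0$ and $c/0=\infty$ for $c>0$. We call the sum in (3) the *energy* of the schedule.

**Proposition 3 (Distances are norms).** For every $p\in\mathcal X$, the function $\|\cdot\|_p$ is a norm with $|\xi|\le\|\xi\|_p\le\sqrt n|\xi|$. It can be evaluated to any accuracy in polynomial time, and

$$
d(x,p)=\|x-p\|_p\qquad\text{for all }x\in S.
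$$

In particular $d(0,p)\le n$, so $\mathcal X$ has diameter at most $2n$. Every point lies in the star of some vertex, so the proposition also computes all distances in $\mathcal X$.

We can now relax the constraint $x\in S$ to $x\in Q$. To return to the complex we use the following rounding. Given $u\in Q$, let $U$ be the set of indices $i$ such that $u_iu_j>0$ for some $j\sim i$. Let $\lambda\in\mathbb R_{>0}^U$ solve

$$
\min\ \sum_{i\in U}u_i^2\lambda_i\qquad\text{subject to}\quad\lambda_i\lambda_j\ge1\ \text{ for all }i\sim j\text{ in }U,\tag{4}
$$

which is a convex program in $\log\lambda$. Set

$$
\pi(u)_i=\begin{cases}\max\{1-\lambda_i,0\}\,u_i,&i\in U,\\ u_i,&i\notin U.\end{cases}
$$

For example, with two incompatible coordinates, $\pi(0.3,0.1)=(0.2,0)$.

**Theorem 4 (Simultaneous rounding).** The map $\pi$ is well defined, sends $Q$ to $S$, and fixes $S$ pointwise. For every $u\in Q$,

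$$
d(\pi(u),p)\le\|u-p\|_p\qquad\text{for all }p\in\mathcal X.
$$

Moreover, given rational $u$ and $\delta>0$, a rational $x\in S$ with $d(x,\pi(u))\le\delta$ can be found in polynomial time.

The point $\pi(u)$ does not depend on $p$. To see why it works, fix $p$. Rounding shortens some coordinates that must drop to zero on the way to $p$, which saves energy and frees time. It also shortens coordinates that $p$ needs, and these are regrown in the freed time. The multipliers of (4) show that the savings pay for the regrowth.

## 3 Polynomial-Time Algorithms for Minimization and Min-Max

### 3.1 G-Convex Algorithm

Algorithm 1 runs the ellipsoid method in the box $Q$, but queries the objective only at rounded points. By Theorem 4, the minorant obtained at the rounded point yields a cut at the original point.

> **Algorithm 1: Star Ellipsoid Method**
>
> Set $\delta=\varepsilon/(72nL)$ and $T=\lceil6n\ln(4nL/\varepsilon)\rceil$. Let $x^0$ be a vertex. For $t=0,\dots,T-1$:
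>
> 1. Round each coordinate of $x^t$ to a nearest integer, and root $\mathcal X$ at the resulting vertex.
> 2. Run the ellipsoid method on $Q$ with $\eta=\delta/n$. Answer a query $u$ as follows.
>    - Find $x\in S$ with $d(x,\pi(u))\le\delta$, and record it.
>    - Call the oracle at $x$ with accuracy $L\delta$, obtaining $m=a+\sum_lb_ld(\cdot,p_l)$.
>    - Apply Fact 1(2) to $\|\cdot\|_{p_l}$ at $u-p_l$, obtaining $g_l$.
>    - Return $g=\sum_lb_lg_l$, restricted to the free coordinates of $Q$. If this vector is zero, end Step 2.
> 3. Estimate $m(x)$ to within $L\delta/2$ for each recorded $x$ and its minorant $m$. Let $x^{t+1}$ be the point with the smallest estimate.
>
> Output $x^T$, in the original coordinates.

**Theorem 5 (Minimization).** Let $F$ be g-convex and $L$-Lipschitz on a finite CAT(0) cube complex, and given by a distance subgradient oracle. Algorithm 1 returns a point with $F(x^T)-\min F\le\varepsilon$. It makes $O(n^3\log^2(2nL/\varepsilon))$ oracle calls and runs in polynomial time.

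### 3.2 Min-Max Algorithm

The class of Definition 2 is closed under maxima, and this gives the min-max result.

**Theorem 6 (Min-max).** In the setting of Section 1.3, an $\varepsilon$-saddle point can be computed deterministically in time polynomial in $n$, the size of $\mathcal Y$, and the encoding lengths of $L$ and $\varepsilon$.

**Corollary 7.** Given rational points $p_1,\dots,p_N$ of a finite CAT(0) cube complex, the following can be solved to accuracy $\varepsilon$ in time polynomial in the input size and $\log(1/\varepsilon)$.

1. The weighted Karcher mean, with accuracy measured in value or in distance.
2. The weighted median, the minimum enclosing ball, and $\min_x\max_l\{d(x,p_l)-r_l\}$ for given radii $r_l$.
3. The distributionally robust mean $\min_x\max_{y\in\mathcal Y}\sum_ly_ld^2(x,p_l)$, for any rational polytope $\mathcal Y$ of probability vectors.

### 3.3 The Case of Tree Space

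Tree space consists of the nonnegative weight vectors on the splits of a leaf set whose support is pairwise compatible, with the induced path metric [BHV01]. There are exponentially many splits, but only those in the input trees matter. Let $E$ be this set, and write $i\sim j$ for incompatible splits. A single star now suffices.

**Corollary 8 (Means of trees).** Corollary 7 holds in tree space, in time polynomial in the number of leaves, the input size and $\log(1/\varepsilon)$. Moreover, let trees $p_l$ have split sets $J_l$ and weights $w_l>0$. Their mean is $\pi(u)$, for any solution $u\in\mathbb R_{\ge0}^E$ of the second-order cone program

$$
\min_{u,\sigma,\tau}\ \sum_{l=1}^Nw_l\left[\sum_{j\in J_l}\frac{(u_j-p_{lj})^2}{1-\sigma_{lj}}+\sum_{i\in E\setminus J_l}\frac{u_i^2}{\tau_{li}}\right],\tag{5}
$$

where $\sigma_{lj},\tau_{li}\in[0,1]$, and $\tau_{li}\le\sigma_{lj}$ whenever $j\in J_l$ and $i\sim j$.

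## 4 A Lower Bound for General G-Convex Functions

In Euclidean space, approximate function values suffice for polynomial-time convex minimization. On cube complexes this fails even with much stronger queries. Let $\mathcal T_k$ consist of $k$ unit segments, called legs, glued at an endpoint $0$. The product $\mathcal T_k^r$ is a CAT(0) cube complex with $n=kr$ and diameter $2\sqrt r$. A *cube query* names a maximal cube and receives the entire restriction of the objective to it.

**Theorem 9 (Exponential lower bound).** Let $k\ge3$. There is a distribution over $\sqrt r$-Lipschitz g-convex functions on $\mathcal T_k^r$ such that any randomized algorithm making $q$ cube queries finds a point of optimality gap below $r/10$ with probability at most $(q+1)e^{-r/40}$.

The required accuracy is a constant fraction, $1/20$, of the Lipschitz constant times the diameter.

The construction also has a discrete consequence. On $\{0,\dots,k\}$, let $a\sqcap b=a\sqcup b=0$ when $a,b$ are distinct and nonzero. Otherwise let $\sqcap$ and $\sqcup$ be the minimum and the maximum. A function on $\{0,\dots,k\}^r$ is *$k$-submodular* if $F(x\sqcap x')+F(x\sqcup x')\le F(x)+F(x')$. Huber and Kolmogorov [HK12] asked whether these functions can be minimized with polynomially many evaluations, as they can for $k\le2$.

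**Corollary 10.** For every $k\ge3$, minimizing a $k$-submodular function of $r$ variables with constant success probability requires $2^{\Omega(r)}$ evaluations.

## 5 Conclusion and Future Work

On CAT(0) cube complexes, the cost of unbounded negative curvature depends sharply on the objective. Problems built from distances to data, including their min-max versions, are solvable in polynomial time with no geometric penalty. General g-convex problems are exponentially hard.

We do not settle the question of [CMB23] for arbitrary g-convex functions on smooth manifolds. We also leave open objectives involving distances between several unknown points, and complexes whose edge lengths are written in binary. An analogue of Theorem 4 for Euclidean buildings would be of particular interest, given their role in scaling problems.

## Appendix A. Proofs for the Exact Convex Relaxation

Throughout, $p\in\mathcal X$ has support $J$. By (1), for $j\in J$,

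$$
i\prec j\ \Rightarrow\ p_i=1,\qquad\qquad i\sim j\ \Rightarrow\ p_i=0.\tag{6}
$$

### A.1 Proof of Proposition 3

**A uniform schedule.** The relation $\prec$ has no cycle within $J$. Indeed, by (1), a coordinate on a cycle takes only the values $0$ and $1$ on $\mathcal X$. Since $\mathcal X$ is connected and contains $0$, that coordinate vanishes identically.

Give the indices of $J$ consecutive intervals of length $1/n$, ending at time $1$, in an order that respects $\prec$. Give every other index the interval $[0,1/n]$. If there is such an index, then $|J|\le n-1$ and the intervals of $J$ start no earlier than $1/n$. By (6), this is a schedule, and all its durations equal $1/n$.

**Norm.** The energy is jointly convex and lower semicontinuous in $(\xi,\sigma,\tau)$, and the schedules form a polytope. Hence the minimum in (3) is attained and is convex in $\xi$. It is also even and homogeneous of degree two. Durations are at most $1$, so $\|\xi\|_p\ge|\xi|$. The uniform schedule gives $\|\xi\|_p\le\sqrt n|\xi|$. Thus $\|\cdot\|_p$ is the gauge of a symmetric convex body, and so a norm.

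**Evaluation.** For $\theta>0$, replace each denominator in (3) by $\tau_i-\sigma_i+\theta$. The new objective is convex and $2|\xi|^2/\theta^2$-Lipschitz in the schedule, so Fact 1(1) applies. Its minimum is at most $\|\xi\|_p^2$.

Average any schedule with the uniform one, using weights $1/(1+n\theta)$ and $n\theta/(1+n\theta)$. The result has durations $(\tau_i-\sigma_i+\theta)/(1+n\theta)$. So the new minimum is at least $\|\xi\|_p^2/(1+n\theta)$. Choosing $\theta$ small gives any accuracy in polynomial time.

**The inequality $d(x,p)\le\|x-p\|_p$.** Take an optimal schedule for $x-p$. Let $\gamma_i$ equal $x_i$ until time $\sigma_i$, equal $p_i$ from time $\tau_i$, and be linear in between. This is well defined, because finite energy forces $x_i=p_i$ when $\sigma_i=\tau_i$. We check that $\gamma$ satisfies (1).

Let $i\prec j$. Then $x_j=0$, since $x\in Q$. If $j\notin J$, then $\gamma_j\equiv0$. If $j\in J$ and $\gamma_j(t)>0$, then $t>\sigma_j\ge\tau_i$, so $\gamma_i(t)=p_i=1$.

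Let $i\sim j$. If neither index is in $J$, one of $x_i,x_j$ is zero and that coordinate stays zero. Otherwise, say $j\in J$, so that $p_i=0$. If $x_j>0$, then $x_i=0$ and $\gamma_i\equiv0$. If $x_j=0$ and $\gamma_j(t)>0$, then $t>\sigma_j\ge\tau_i$, so $\gamma_i(t)=0$.

Thus $\gamma$ is a path in $\mathcal X$, and $d^2(x,p)\le\int_0^1|\dot\gamma|^2=\|x-p\|_p^2$.

**The reverse inequality.** Let $\gamma:[0,1]\to\mathcal X$ be the constant-speed geodesic from $x$ to $p$. Let $\tau_i$ be the first time at which $\gamma_i=p_i$. Put $\sigma_j=\inf\{t:\gamma_j(t)>0\}$ for $j\in J$, and $\sigma_i=0$ otherwise. Then $\sigma\le\tau$, and $\gamma_i(\sigma_i)=x_i$ for every $i$.

Suppose $j\in J$, and $i\prec j$ or $i\sim j$. Whenever $\gamma_j(t)>0$, (1) and (6) give $\gamma_i(t)=p_i$. Hence $\tau_i\le\sigma_j$, and $(\sigma,\tau)$ is a schedule. By Cauchy–Schwarz,

$$
\|x-p\|_p^2\le\sum_i\frac{(x_i-p_i)^2}{\tau_i-\sigma_i}\le\sum_i\int_{\sigma_i}^{\tau_i}\dot\gamma_i^2\le d^2(x,p).\qquad\blacksquare
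$$

### A.2 Proof of Theorem 4

The set $U$ is empty exactly when $u\in S$. In that case $\pi(u)=u$, and Proposition 3 gives the result. Assume that $U$ is nonempty.

**The program (4).** With $\alpha=\log\lambda$, we minimize the strictly convex function $\sum_{i\in U}u_i^2e^{\alpha_i}$ subject to $\alpha_i+\alpha_j\ge0$ for $i\sim j$ in $U$. Let $u_*=\min_{i\in U}u_i$ and $M=\lceil\ln(n/u_*^2)\rceil$.

The point $\alpha=0$ is feasible, with value at most $n$. Any feasible point that is at least as good has $\alpha_i\le M$ for all $i$. Every index of $U$ has a neighbor in $U$, so such a point also has $\alpha_i\ge-M$. Hence there is a unique minimizer.

The constraints are linear, so there are multipliers $\omega_{ij}=\omega_{ji}\ge0$ with

$$
u_i^2\lambda_i=\sum_{j\in U:\,j\sim i}\omega_{ij},\qquad\qquad \omega_{ij}>0\ \Rightarrow\ \lambda_i\lambda_j=1.\tag{7}
$$

Write $z=\pi(u)$, $\rho_i=\min\{1,\lambda_i\}$ and $\kappa_i=\min\{1,1/\lambda_i\}$. Then $z_i=(1-\rho_i)u_i$ on $U$, and

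$$
\rho_i=\lambda_i\kappa_i,\qquad \rho_i\ge\kappa_j\ \text{ if }i\sim j,\qquad \rho_j=\kappa_i\ \text{ if }\omega_{ij}>0.\tag{8}
$$

If $i\sim j$ and $u_iu_j>0$, then one of $\lambda_i,\lambda_j$ is at least $1$, so $z_iz_j=0$. Since also $0\le z\le u$, we have $z\in S$.

**A new schedule.** Fix $p$, and take an optimal schedule $(\sigma,\tau)$ for $u-p$. We may assume $\tau_i=0$ whenever $i\notin J$ and $u_i=0$, since this preserves both (2) and the energy.

For $i\in U\setminus J$, finite energy gives $\tau_i>0$. Every $j\in U\cap J$ has a neighbor $i\in U$, and $i\notin J$ by (6). Hence $\sigma_j\ge\tau_i>0$. Define

$$
\tau_i'=(1-\rho_i)\tau_i\quad(i\in U\setminus J),\qquad\quad\sigma_j'=(1-\kappa_j)\sigma_j\quad(j\in U\cap J),
$$

and leave all other times unchanged.

We claim that $(\sigma',\tau')$ is a schedule. We still have $\sigma'\le\tau'$, and no finishing time has increased. So only the constraints $\tau_i'\le\sigma_j'$ with $j\in U\cap J$ need checking. Such a $j$ has no predecessor under $\prec$, because $u\in Q$ and $u_j>0$. Let $i\sim j$, so that $i\notin J$. If $u_i=0$, then $\tau_i'=0$. Otherwise $i\in U$, and (8) gives

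$$
\tau_i'=(1-\rho_i)\tau_i\le(1-\kappa_j)\sigma_j=\sigma_j'.
$$

**Comparing energies.** We compare the energy of $(\sigma',\tau')$ for $z-p$ with that of $(\sigma,\tau)$ for $u-p$. Terms outside $U$ do not change.

For $i\in U\setminus J$, the term $u_i^2/\tau_i$ becomes $z_i^2/\tau_i'=(1-\rho_i)u_i^2/\tau_i$. This also holds for $\rho_i=1$, by the convention $0/0=0$. Using (8), the total decrease is

$$
A=\sum_{i\in U\setminus J}\frac{\rho_iu_i^2}{\tau_i}=\sum_{i\in U\setminus J}\frac{\kappa_i}{\tau_i}\,u_i^2\lambda_i.
$$

For $j\in U\cap J$, the inequality $(a+b)^2/(s+t)\le a^2/s+b^2/t$ gives

$$
\frac{(p_j-z_j)^2}{\tau_j-\sigma_j'}=\frac{\big((p_j-u_j)+\rho_ju_j\big)^2}{(\tau_j-\sigma_j)+\kappa_j\sigma_j}\le\frac{(p_j-u_j)^2}{\tau_j-\sigma_j}+\frac{\rho_j^2u_j^2}{\kappa_j\sigma_j}.
$$

So the total increase is at most

$$
B=\sum_{j\in U\cap J}\frac{\rho_j}{\sigma_j}\,u_j^2\lambda_j.
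$$

Every neighbor $i$ of an index $j\in J$ lies outside $J$ and has $\tau_i\le\sigma_j$. Therefore, by (7) and (8),

$$
B=\sum_{\substack{j\in U\cap J,\ i\in U\setminus J\\ i\sim j}}\frac{\rho_j}{\sigma_j}\,\omega_{ij}\ \le\sum_{\substack{j\in U\cap J,\ i\in U\setminus J\\ i\sim j}}\frac{\kappa_i}{\tau_i}\,\omega_{ij}\ \le\ A.
$$

Hence $\|z-p\|_p\le\|u-p\|_p$. By Proposition 3, the left side equals $d(z,p)$.

**Computation.** On $[-M,M]^U$, the objective of (4) is $ne^M$-Lipschitz and $u_*^2e^{-M}$-strongly convex in $\alpha$. The number $M$ is polynomial in the encoding length of $u$. So Fact 1(1) approximates the optimal $\alpha$ to any accuracy in polynomial time.

Each $z_i$ with $i\in U$ is a $1$-Lipschitz function of $\alpha_i$. Rounding down therefore gives a rational $x$ with $0\le x\le z$ and $|x-z|\le\delta$. The segment from $x$ to $z$ lies in $S$, so $d(x,z)\le\delta$. $\blacksquare$

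## Appendix B. Proofs for our Algorithms

### B.1 Proof of Theorem 5

**One round.** Rounding preserves coordinates equal to $0$ or $1$, so Step 1 produces a vertex of $\mathcal X$. Let $s$ minimize $F$ on its star $S$. We claim that

$$
F(x^{t+1})\le F(s)+6L\delta.\tag{9}
$$

For a query $u$, with recorded point $x$ and minorant $m$, define the affine function

$$
\ell(u')=a+\sum_lb_l\langle g_l,u'-p_l\rangle.
$$

By Proposition 3 and the choice of $g_l$, we have $\ell\le m\le F$ on $S$. Also $|g_l|^2\le\|g_l\|_{p_l}\le\sqrt n|g_l|$, so $\ell$ is $L\sqrt n$-Lipschitz. By Theorem 4,

$$
\ell(u)\ge a+\sum_lb_l\|u-p_l\|_{p_l}-L\delta\ge m(\pi(u))-L\delta\ge m(x)-2L\delta\ge F(x)-3L\delta.
$$

Let $C\subset Q$ be a cube of side $\delta/n$, of the same dimension as $Q$, that contains $s$. Its diameter is at most $\delta/\sqrt n$, so $\ell\le F(s)+L\delta$ on $C$.

Suppose that every recorded point has $F(x)>F(s)+4L\delta$. Then, for every query $u$, we have $\ell(u')<\ell(u)$ for all $u'\in C$. So every returned vector is nonzero and every halfspace contains $C$. This contradicts Fact 1(3).

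Thus some recorded point has $F(x)\le F(s)+4L\delta$. The estimate in Step 3 lies in $[F(x)-\frac32L\delta,\ F(x)+\frac12L\delta]$, so the selection loses at most $2L\delta$ more. This proves (9).

**Progress across rounds.** Let $x^*$ minimize $F$ on $\mathcal X$, and put $\Delta_t=F(x^t)-F(x^*)$. After Step 1, all coordinates of $x^t$ are at most $1/2$. Consider the point at fraction $1/(6n)$ along the geodesic from $x^t$ to $x^*$. The diameter is at most $2n$, so this point is within distance $1/3$ of $x^t$. Its coordinates are below $1$, and hence it lies in $S$. By g-convexity and (9),

$$
\Delta_{t+1}\le\Big(1-\frac1{6n}\Big)\Delta_t+6L\delta.
$$

Since $\Delta_0\le2nL$, we get $\Delta_T\le2nLe^{-T/(6n)}+36nL\delta\le\varepsilon$.

**Cost.** Each of the $T$ rounds makes $O(n^2\log(2nL/\varepsilon))$ oracle calls. Each query is answered in polynomial time, by Fact 1(2), Proposition 3 and Theorem 4. A round depends on the previous one only through a vertex, so encoding lengths do not grow across rounds. $\blacksquare$

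### B.2 Proof of Theorem 6

Let $F(x)=\max_yf(x,y)$ and $G(y)=\min_xf(x,y)$. Both are $L$-Lipschitz. The function $F$ is g-convex, and $G$ is concave.

We use Fan's minimax theorem [Fan53]. It gives $\min_x\sup_yf=\sup_y\min_xf$ when $\mathcal X$ is compact, each $f(\cdot,y)$ is continuous, $f$ is concave in $y$, and the following holds: for all $x,x'$ and $\theta\in[0,1]$, some $x''$ satisfies $f(x'',\cdot)\le(1-\theta)f(x,\cdot)+\theta f(x',\cdot)$. Here we take $x''$ on the geodesic from $x$ to $x'$. Thus $\min F=\max G$.

We can evaluate $f(x,y)$ to any accuracy, by calling the oracle and computing $m(x)$ with Proposition 3. Given $x$, Fact 1(1) therefore finds $y$ with $f(x,y)\ge F(x)-\delta/2$. A minorant of $f(\cdot,y)$ with accuracy $\delta/2$ at $x$ is a minorant of $F$ with accuracy $\delta$. So $F$ has a distance subgradient oracle, and Theorem 5 finds $\hat x$ with $F(\hat x)\le\min F+\varepsilon/2$.

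Theorem 5 applied to $f(\cdot,y)$ evaluates $G(y)$ to any accuracy. Fact 1(1) then finds $\hat y$ with $G(\hat y)\ge\max G-\varepsilon/2$. Hence $F(\hat x)-G(\hat y)\le\varepsilon$. We have nested a constant number of polynomial-time routines, so the total time is polynomial. $\blacksquare$

### B.3 Proofs of Corollaries 7 and 8

**Proof of Corollary 7.** Each problem has the form of Section 1.3, with

$$
f(x,y)=\sum_ly_l\,(d(x,p_l)-r_l)\qquad\text{or}\qquad f(x,y)=\sum_ly_l\,d^2(x,p_l).
$$

The set $\mathcal Y$ is a single probability vector, the simplex, or the given polytope. We can take $L=4n^2N$.

The first function is its own minorant. For the second, compute rational $c_l\in[0,2n]$ with $(c_l-d(x,p_l))^2\le\delta$, and return

$$
m=\sum_ly_l\big(2c_l\,d(\cdot,p_l)-c_l^2\big).
$$

The difference $f(\cdot,y)-m=\sum_ly_l(d(\cdot,p_l)-c_l)^2$ is nonnegative everywhere and at most $\delta$ at $x$. So Theorem 6 applies. For the mean, an error of $\varepsilon^2$ in value gives an error of at most $\varepsilon$ in distance. $\blacksquare$

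**Proof of Corollary 8.** Rescale so that all input edge lengths are at most $1$. Let $\mathcal X$ be the complex (1) on the index set $E$, with $\prec$ empty. It has polynomially many coordinates and equals its own star.

Consider the map $c$ that deletes the splits outside $E$ and truncates the remaining lengths at $1$. It sends tree space into $\mathcal X$, fixes $\mathcal X$, and does not increase the length of any path. Hence distances in $\mathcal X$ agree with those in tree space, and $d(c(x),p_l)\le d(x,p_l)$ for all $x$ and $l$. Our objectives are nondecreasing in these distances, so Corollary 7 on $\mathcal X$ solves them on tree space.

When $\prec$ is empty, an optimal schedule for $p_l$ may be taken with $\tau_j=1$ on $J_l$. So minimizing (5) over $\sigma,\tau$ gives $\sum_lw_l\|u-p_l\|_{p_l}^2$. This function is continuous and coercive, so it has a minimizer on $\mathbb R_{\ge0}^E$.

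Let $u$ be any minimizer. Both (5) and $\pi$ commute with rescaling, so we may assume $u\in Q$. For every $x\in\mathcal X$, Theorem 4 and Proposition 3 give

$$
\sum_lw_l\,d^2(\pi(u),p_l)\le\sum_lw_l\|u-p_l\|_{p_l}^2\le\sum_lw_l\|x-p_l\|_{p_l}^2=\sum_lw_l\,d^2(x,p_l).
$$

Thus $\pi(u)$ is the mean. $\blacksquare$

## Appendix C. Proofs of the Lower Bounds

Let $d_0$ be the metric of $\mathcal T_k$, and identify $1,\dots,k$ with the tips of its legs. For a tip $a$ and $t\in[0,1]$, let $ta$ be the point of that leg at distance $t$ from $0$. For $z\in\{1,\dots,k\}^r$, define

$$
h_z(x,t)=\sum_{i=1}^rd_0(x_i,tz_i)-\frac{rt}{10},\qquad F_z(x)=\min_{t\in[0,1]}h_z(x,t).
$$

Also let $F_0(x)=\sum_id_0(x_i,0)$, which is nonnegative.

**Proof of Theorem 9.** The function $h_z$ is jointly g-convex on $\mathcal T_k^r\times[0,1]$, so its partial minimum $F_z$ is g-convex. Each $h_z(\cdot,t)$ is $\sqrt r$-Lipschitz, and hence so is $F_z$. Also $F_z(z)\le-r/10$.

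A maximal cube is specified by one leg per factor, that is, by some $c\in\{1,\dots,k\}^r$. Suppose that $c$ and $z$ agree in $e$ positions, and let $x$ lie in this cube. Where they agree, $d_0(x_i,tz_i)\ge d_0(x_i,0)-t$. Elsewhere, $d_0(x_i,tz_i)=d_0(x_i,0)+t$. Therefore

$$
h_z(x,t)\ge F_0(x)+(0.9r-2e)\,t,\qquad h_z(x,0)=F_0(x).
$$

If $e\le0.45r$, then $F_z=F_0$ on the whole cube.

Choose $z$ uniformly. For a fixed $c$, the variable $e$ is binomial with mean at most $r/3$. Hoeffding's inequality gives

$$
\Pr[e>0.45r]\le\exp\big(-2r(0.45-\tfrac13)^2\big)\le\exp(-r/40).
$$

Fix the random bits of the algorithm and run it on $F_0$. This determines its $q$ queried cubes and a cube containing its output, all independently of $z$. With probability at least $1-(q+1)\exp(-r/40)$, the functions $F_z$ and $F_0$ agree on all of these cubes. The run on $F_z$ is then identical. Its output has nonnegative value, and so has gap at least $r/10$. Averaging over the random bits finishes the proof. $\blacksquare$

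**Proof of Corollary 10.** At a vertex $x\in\{0,\dots,k\}^r$, the function $h_z(x,\cdot)$ is affine. So its minimum is attained at some $t\in\{0,1\}$.

For $a,b\in\{0,\dots,k\}$, a tip $c$, and $t,t'\in\{0,1\}$, we claim that

$$
d_0(a\sqcap b,\min\{t,t'\}c)+d_0(a\sqcup b,\max\{t,t'\}c)\le d_0(a,tc)+d_0(b,t'c).\tag{10}
$$

By symmetry there are three cases.

- If $a=b$, equality holds.
- If $a=0$ and $b\ne0$, equality holds unless $(t,t')=(1,0)$. In that case (10) reads $d_0(b,c)\le2$.
- If $a,b$ are distinct and nonzero, the left side is $t+t'$. The right side is $2$ when $t=t'=0$, at least $1$ when $t\ne t'$, and at least $d_0(a,b)=2$ when $t=t'=1$.

Now take vertices $x,x'$ with optimal values $t,t'\in\{0,1\}$. Summing (10) over the coordinates gives

$$
F_z(x\sqcap x')+F_z(x\sqcup x')\le h_z(x,t)+h_z(x',t')=F_z(x)+F_z(x').
$$

So the restriction of $F_z$ to the vertices is $k$-submodular, and its minimum is at most $-r/10$. One cube query simulates one evaluation. By the proof of Theorem 9, an algorithm making $q$ evaluations outputs a vertex of negative value with probability at most $(q+1)\exp(-r/40)$. $\blacksquare$
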